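\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Int}{\operatorname{int}}

\title[Tunnel numbers of satellites]{A satellite knot with smaller tunnel number than its companion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a pattern $P$ and hyperbolic knots $C_k$ in $S^3$ such that $C_k$ has tunnel number at least $10k^2$, while the satellite $P(C_k)$ has tunnel number at most $9k^2+O(k)$. Thus the tunnel number of a satellite can lie arbitrarily far below that of its companion. In particular, cutting a 3-manifold along an incompressible torus can raise Heegaard genus by an arbitrarily large amount, which disproves a conjecture of Schirmer.
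\end{abstract}

\maketitle

\section{Introduction}

Schubert \cite{Sb} proved that the bridge number of a satellite knot is at least that of its companion. We show that tunnel number behaves differently: Theorem~\ref{main} gives a single pattern $P$ and hyperbolic knots $C_k$ for which $t(C_k)-t(P(C_k))$ is unbounded. Earlier results point the other way. The inequality $t(P(C))\geq t(C)$ holds when $t(P(C))=1$ \cite{MS}, for connected sums \cite{Sc}, and for cables \cite{WZ}. Li \cite{Li} proved the corresponding inequality between a satellite and its pattern knot. For general incompressible surfaces there are linear lower bounds with a constant smaller than one \cite{Jo,S2}. Schirmer \cite[\S4]{Sc} conjectured that a piece cut off by a separating incompressible surface has Heegaard genus at most that of the whole manifold plus the genus of the surface. Our examples contradict this for a torus in a knot exterior.

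The construction resembles the exchange by which Berge \cite[\S3]{Be} obtains a second genus two splitting from a first. A solid torus cut off by an annulus can be passed across a Heegaard surface without raising the genus, provided it arrives along a primitive annulus. Our companions contain many solid tori, each of which costs a handle unless it can be absorbed in this way. In the exterior of the companion, the exchanges must be made through annuli parallel to the boundary, and no one system of annuli serves all of them. The exterior of the pattern contains a pair of pants, parallel copies of which do. A distance condition controls the possible splittings.

The use of primitive meridians to lower tunnel number goes back to Morimoto \cite{Mo} and Kobayashi \cite{Ko}, and knots assembled from tangles of high distance appear in \cite{BT}. Lemma~\ref{spine} is a version of the arguments of \cite{Ha,BS}, and the labelling in Claim~\ref{separate} follows \cite{BSS}.

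\section{Preliminaries}

Manifolds are compact and orientable. If $K$ is a knot in $S^3$, then $E(K)$ is its exterior, $g(E(K))$ is the Heegaard genus of $E(K)$, and $t(K)=g(E(K))-1$ is the \emph{tunnel number} of $K$. A \emph{pattern} is a knot $P$ in a solid torus $V$ which is not a core and does not lie in a ball. Identifying $V$ with a tubular neighborhood of a nontrivial knot $C$ turns $P$ into a \emph{satellite} $P(C)$ with \emph{companion} $C$. Then $\partial V$ is an incompressible torus in $E(P(C))$ which cuts off $E(C)$. The framing of the identification will not matter.

Suppose a 3-manifold $Z$ is attached to another along a surface $Z_0\subset\partial Z$. The attachment \emph{costs} at most $h$ if $Z$ is obtained from $Z_0\times I$ by adding $h$ 1-handles and any number of 2-handles and 3-handles. Since handles can be reordered by index, a knot exterior built from a ball by attachments of total cost $h$ has Heegaard genus at most $h$.

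\subsection{Thin surfaces and slices} \label{slices}

A Heegaard surface is \emph{strongly irreducible} if every compressing disk on one side meets every compressing disk on the other. We use the following theorem of Scharlemann and Thompson \cite{ST}, with the formula of \cite[Lemma 2]{SS}.

\begin{thm} \label{thin}
Let $X$ be the exterior of a nontrivial knot. There is a closed incompressible surface $\TT\subset X$, without sphere components, which cuts $X$ into pieces $N$ having strongly irreducible Heegaard surfaces $H_N$. No $H_N$ bounds products on both sides, and
$$2-2g(X)=\sum_N\chi(H_N)-\chi(\TT).$$
\end{thm}

We call the pieces \emph{slices}. Every component of $\TT$ separates $X$. So if $N$ is a connected union of slices, amalgamation \cite{S1} gives a Heegaard splitting of $N$ of genus
$$\hat g(N)=\sum g(H_{N'})-\sum g(T),$$
where $N'$ runs over the slices in $N$ and $T$ over the components of $\TT$ interior to $N$. We have $\hat g(X)=g(X)$. A Heegaard surface has genus at least that of each boundary component, so enlarging $N$ does not decrease $\hat g(N)$. In particular, each $H_N$ and each component of $\TT$ has genus at most $g(X)$.

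The integers $\frac12\chi(\partial N)-\chi(H_N)$, one for each slice, have sum $2g(X)-2$. Each is positive, since otherwise both compression bodies of $N$ would be products or solid tori, and $N$ is neither closed nor a solid torus. Hence there are at most $2g(X)-2$ slices, and the \emph{total genus} of $\TT\cup H_N$, the sum of the genera of its components, is at most $2g(X)^2$.

\subsection{Blocks and their distance}

Let $\Sigma$ be a closed surface of positive genus with at least four marked points. In the vertical tangle in $\Sigma\times I$, tie a trefoil in one strand, using one minimum below the middle level and one maximum above it. The exterior of this tangle is a \emph{model block}. Its \emph{middle surface} $\Theta$ divides it into halves $B^-$ and $B^+$.

Each half is a boundary connected sum of $F\times I$ and $A\times I$, where $F$ is the bottom or top of the block and $A$ is an annulus. The surface $\Theta$ is the connected sum of $F\times\{1\}$ and $A\times\{1\}$, and $A\times\{0\}$ is the meridional annulus around the minimum or maximum. An outermost arc argument shows that the disk defining the sum is, up to isotopy, the only compressing disk for $\Theta$ in that half.

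An \emph{ordinary block} is obtained from a model block by regluing the halves by a homeomorphism $\psi$ of $\Theta$ which fixes $\partial\Theta$ pointwise and satisfies
\begin{equation} \label{psi}
\rho\circ\psi_*=\rho\quad\text{for every homomorphism }\rho:\pi_1(\Theta)\to S_3.
\end{equation}
It is again the exterior of a tangle in a product $\Sigma\times I$, and each strand runs from bottom to top.

An \emph{end block} is defined as follows. Its half $B^-$ is the exterior of at least three trivial arcs in a handlebody of positive genus. Its other half $B^+$ is the exterior of a tangle in a collar. One arc of this tangle is parallel to an arc $\beta$ in the boundary of the handlebody, joining endpoints of two different trivial arcs, and the others are vertical. Thus $B^+$ has the same form as a half of a model block. We also use end blocks upside down.

For any block $B$, let $\DD^\pm$ be the set of essential nonperipheral curves in $\Theta$ which bound disks in $B^\pm$. The \emph{distance} of $B$ is the distance between $\DD^-$ and $\DD^+$ in the curve complex of $\Theta$.

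\begin{lem} \label{large}
Ordinary blocks and end blocks can be chosen to have arbitrarily large distance.
\end{lem}

\begin{proof}
For an ordinary block, $\DD^-$ and $\DD^+$ are single curves. Some power of any pseudo-Anosov map fixing $\partial\Theta$ satisfies \eqref{psi}, and the iterates of a pseudo-Anosov map move a curve arbitrarily far \cite{MM}.

For an end block, there are curves arbitrarily far from $\DD^-$, because bridge surfaces of the given genus and bridge number can have arbitrarily large distance \cite{BTY}. Any curve is disjoint from a nonseparating curve, and the latter is disjoint from some choice of $\beta$. So $\DD^+$ can be put within distance two of any given curve.
\end{proof}

Each half of a block is obtained from $\Theta\times I$ by attaching 2-handles. So a block is a regular neighborhood of a 2-complex in its interior, consisting of $\Theta$ less a collar of $\partial\Theta$, together with disjoint disks on the two sides. Any complex isotopic to one of this form is a \emph{spine} of the block.

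\subsection{Local coefficients} \label{local}

A character $\epsilon:\pi_1(Z)\to\{\pm1\}$ defines a local system $\FF_\epsilon$ with fiber the field $\FF_3$. Write $S_3=\FF_3\rtimes\{\pm1\}$. Then 1-cocycles on $\pi_1(Z)$ with values in $\FF_\epsilon$ correspond to lifts of $\epsilon$ to $S_3$. If $Z_0\subset Z$ is connected and contains the base point, the elements of $H^1(Z,Z_0;\FF_\epsilon)$ correspond to the lifts which equal $\epsilon$ on $\pi_1(Z_0)$.

Suppose $Z$ is a union of consecutive ordinary blocks, and cut it along one middle surface $\Theta$. A homomorphism $\pi_1(Z)\to S_3$ is a pair of homomorphisms, one on each side, which agree on $\pi_1(\Theta)$. By \eqref{psi}, the same pairs occur whether or not we reglue. Hence, in counting characters and lifts, we may replace ordinary blocks by model blocks.

\section{Stages and pairs of pants} \label{stages}

Let $U$ be a handlebody of genus $q>2k$ containing a tangle with $6k$ endpoints. Choose distinct endpoints $w$ and $d_i,x_i,y_i$, for $1\leq i\leq k$. We call the $d_i$ and $x_i$ \emph{cut}, and the $y_i$ \emph{knotted}. A \emph{stage} enlarges $U$ and its tangle in five steps.
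\begin{enumerate}
\item Add an ordinary block with its trefoil on $w$.
\item Choose one curve in $\partial U$ for each cut point. These $2k$ curves are to be disjoint, to miss the endpoints, and to be dual to a system of disjoint meridian disks of $U$. Attach a 2-handle along each curve, and add its cocore to the tangle.
\item Add $k$ ordinary blocks, with trefoils on $y_1,\dots,y_k$ in turn.
\item For each cut point, attach a 1-handle with one foot at that point and the other at one end of the corresponding cocore. Add its core to the tangle. The other end of the cocore inherits the name of the cut point.
\item Add an ordinary block with its trefoil on $w$.
\end{enumerate}
The result is again a handlebody of genus $q$. The new part of the tangle consists of $6k$ \emph{strands}, each running from the bottom of the stage to its top. We name the strands by their endpoints.

Removing the new arcs from the handles in steps (2) and (4) leaves only collars. So the exterior $Q$ of the stage is the union of its $k+2$ blocks. The top of block (1) consists of the bottom of the next block together with $2k$ meridional annuli, the \emph{lower annuli}. Likewise, the bottom of block (5) consists of the top of the previous block together with $2k$ \emph{upper annuli}. A cut strand rises to its upper annulus, descends to its lower annulus, and rises again. Turned upside down, $Q$ has the same description.

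The next theorem is the source of the small splittings. Let $\Pi$ be a pair of pants.

\begin{thm} \label{fold}
For each $i$, glue a copy of $\Pi\times[0,5]$ to $Q$ by identifying $\partial\Pi\times[0,5]$ with the three annuli around the strands $d_i,x_i,y_i$, with $\partial\Pi\times\{0\}$ at the bottom. Attaching the resulting manifold along the bottom of $Q$ and the copies of $\Pi\times\{0\}$ costs at most $2k+2$.
\end{thm}

\begin{proof}
After an isotopy of the gluing maps, the upper annuli of $d_i$ and $x_i$ correspond to $[1,2]$. Their lower annuli, and the annulus around the minimum of $y_i$, correspond to $[3,4]$. We use the fact that $\Pi\times I$ is obtained from collars of any two of its three vertical annuli by adding a single 1-handle. Attach the pieces in the following order.

First attach block (1) along its bottom, at cost one.

Next, for each $i$, attach $\Pi\times[3,4]$ along the two lower annuli. Each of these $k$ attachments costs one.

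Now attach the blocks of step (3) in order. The $i$th is attached along its bottom and along the annulus around its minimum, which lies in the third vertical annulus of the $i$th copy of $\Pi\times[3,4]$. Its lower half is obtained from collars of these two surfaces by adding one 1-handle, and its upper half is a 2-handle attachment. So each of these $k$ attachments costs one.

Next attach the copies of $\Pi\times[0,3]$. Each is attached along all of its boundary except two upper annuli. Turning the handle decomposition above upside down, this requires just one 2-handle, and costs nothing.

The entire bottom of block (5), including the upper annuli, now lies in the manifold already built. Attach that block, at cost one. Finally attach the copies of $\Pi\times[4,5]$ along $\Pi\times\{4\}\cup\partial\Pi\times[4,5]$, which costs nothing.
\end{proof}

\begin{rem}
The collars of the upper annuli are the solid tori mentioned in the introduction. Attached directly, the two which belong to $d_i$ and $x_i$ would cost one handle each. The pair of pants absorbs both for the price of one, and it does not matter which of its three boundary curves follows the knotted strand.
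\end{rem}

Say that a pattern $P\subset V$ \emph{misses a pair of pants} if it is disjoint from a properly embedded pair of pants $\Pi\subset V$ whose boundary curves are meridians, not all oriented in the same direction. Such a pattern has winding number zero.

\begin{lem} \label{pattern}
There is a pattern which misses a pair of pants.
\end{lem}

\begin{proof}
Take three parallel meridian disks of $V$, and join the first to the second, and the second to the third, by disjoint tubes. The result is a nonseparating pair of pants $\Pi$ of the required kind. Cutting $V$ along $\Pi$ gives a connected manifold bounded by a surface of genus two. By \cite{My}, this manifold contains a knot $P$ whose exterior is irreducible and has incompressible boundary. Regluing shows that the exterior of $P$ in $V$ is irreducible, so $P$ does not lie in a ball. It is not a core, since its winding number is zero.
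\end{proof}

\section{An example of a satellite with smaller tunnel number than its companion}

Fix $k\geq1$ and put
$$q=5k^2-3k+1,\qquad G=q+3k=5k^2+1.$$
All blocks used below are to have distance greater than $24G^2+5$, which Lemma~\ref{large} allows.

Begin with an end block made from $3k+1$ trivial arcs in a handlebody of genus $q$. Its tangle has $6k$ endpoints. Number them so that its arcs join $2i$ to $2i+1$, modulo $6k$. Put $w=2$ and
$$u_i=2i-1,\qquad d_i=4k+2-2i,\qquad v_i=4k+2i-1\qquad(1\leq i\leq k).$$
Add $2k+2$ stages, numbered $j=0,\dots,2k+1$, taking
$$(x_i,y_i)=(v_i,u_i)\ \text{ for $j$ odd},\qquad (x_i,y_i)=(u_i,v_i)\ \text{ for $j$ even}.$$
Finally, glue on a second end block of the same kind, upside down. Choose the gluing so that the two handlebodies form $S^3$, and so that the new arcs join $2i-1$ to $2i$.

The result is a knot $C_k\subset S^3$. Each numbered point determines a strand running through all the stages. The knot traverses these strands in the order $1,2,\dots,6k$, going up the odd ones and down the even ones.

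\begin{thm} \label{main}
Let $P$ be any pattern which misses a pair of pants. There is a constant $c$, depending only on $P$, such that for every $k\geq1$ the knot $C_k$ is hyperbolic and
$$t(C_k)\geq10k^2,\qquad t(P(C_k))\leq9k^2+10k+6+c.$$
In particular, there is a pattern for which $t(C)-t(P(C))$ is unbounded as $C$ ranges over hyperbolic knots.
\end{thm}

\begin{proof}
The lower bound is Theorem~\ref{lower}, and Corollary~\ref{hyperbolic} gives hyperbolicity. The upper bound is Proposition~\ref{upper}. Lemma~\ref{pattern} supplies a pattern.
\end{proof}

The rest of this section concerns the companion. Subsection~\ref{notation} fixes notation for its exterior, and Subsection~\ref{genus} proves the lower bound, followed by the three lemmas on which that proof rests.

\subsection{The exterior of $C_k$} \label{notation}

Let $X=E(C_k)$. It is a union of blocks $B_0,\dots,B_m$, in which consecutive blocks meet in a connected surface $\Phi_\nu=B_\nu\cap B_{\nu+1}$. We call these surfaces \emph{fronts}. Each front has meridional boundary and Euler characteristic $2-2G$.

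Let $\CC=\mathbb{A}\times S^1$ be a collar of $\partial X$, where $\mathbb{A}$ is an annulus and $S^1$ is the meridian direction. Outside $\CC$, each front has a product neighborhood. Removing $\CC$ and these neighborhoods from $X$ leaves a copy $R_\nu$ of each block, namely $B_\nu$ less a collar of its boundary.

A closed surface in $X$ is \emph{standard} if it meets $\CC$ in the product of $S^1$ with a 1-manifold in $\mathbb{A}$, and the rest of it consists of level copies of fronts in their product neighborhoods. A standard surface misses every $R_\nu$. A component containing $n$ copies of fronts has genus $n(G-1)+1$, and if $n=0$ it is a torus in $\CC$.

\subsection{The Heegaard genus of $X$} \label{genus}

\begin{thm} \label{lower}
The Heegaard genus of $X$ is at least $2G-1=10k^2+1$.
\end{thm}

\begin{proof}
Suppose $g(X)\leq2G-2$. Lemma~\ref{spine}(1) shows that $C_k$ is nontrivial, so Theorem~\ref{thin} applies. By Subsection~\ref{slices}, the surface $\TT\cup H_N$ has total genus at most $8G^2$ for every slice $N$. By Lemma~\ref{standard} we may assume $\TT$ is standard. Then each $R_\nu$ lies in a slice. Each component of $\TT$ contains at most one copy of a front, because its genus is less than $2G-1$.

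\begin{claim} \label{separate}
If $B_\nu$ and $B_{\nu'}$ are distinct ordinary blocks, then $R_\nu$ and $R_{\nu'}$ lie in different slices.
\end{claim}

\begin{proof}[Proof of Claim \ref{separate}]
Suppose both lie in a slice $N=W_1\cup_HW_2$, where $H=H_N$. Take homology with coefficients in $\FF_\epsilon$, where $\epsilon$ sends the meridian of $C_k$ to $-1$.

By Lemma~\ref{colorings}(1), $H_2(R_\nu)\neq0$. The manifold $X-\Int R_\nu$ is connected and has boundary other than $\partial R_\nu$, so $H_3(X,R_\nu)=0$. Thus $R_\nu$ carries a nonzero class $z\in H_2(X)$.

Every component of $\TT\cup\partial X$ contains a meridian, and so has $H_2=0$. It follows that $H_2(W_1)=H_2(W_2)=0$. It also follows, by Mayer--Vietoris, that the direct sum of the groups $H_2$ of the slices injects into $H_2(X)$. Hence $z$ is carried neither by $W_1$, nor by $W_2$, nor by any slice other than $N$. Moreover, neither $W_1$ nor $W_2$ is a product, since otherwise $N$ would be a compression body and $H_2(N)$ would vanish.

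Let $H'$ be any surface isotopic to $H$ in $N$. Give $B_\nu$ the label $i\in\{1,2\}$ if some curve in $H'\cap\Int B_\nu$ bounds a compressing disk for $H'$ on the side corresponding to $W_i$. We show that $B_\nu$ has at least one label.

Apply Lemma~\ref{spine}(2) to $S=\TT\cup H'$, to get a spine of $B_\nu$ which meets $S$ only in circles bounding disks in the spine. Suppose one of these circles is essential in $S$, and take such a circle innermost in the spine. It is null-homotopic in a component of $X$ cut along $S$, so by Dehn's Lemma it bounds a compressing disk for $S$. As $\TT$ is incompressible, the circle lies in $H'$, and $B_\nu$ has a label. Otherwise all of the circles bound disks in $S$. Since $\pi_2(X)=0$, exchanging disks then homotopes the spine into one component of $X$ cut along $S$. That component would carry $z$, which is impossible.

The same argument shows that $B_{\nu'}$ has a label. By strong irreducibility, the two blocks cannot have different labels. So for each $H'$, either both blocks have just the label 1, or both have just the label 2. Labels persist under small isotopies of $H'$, so the alternative which holds is the same for all $H'$. But an isotopy of $N$ will move a compressing disk of either $W_1$ or $W_2$ into $R_\nu$. This is a contradiction.
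\end{proof}

For $0\leq j\leq2k$, consider the front between stages $j$ and $j+1$. The blocks on both sides of it are ordinary. By Claim~\ref{separate}, some component $T_j$ of $\TT$ contains a copy of this front.

The surface $T_j$ has genus $G$, and the rest of it lies over $3k$ disjoint arcs in $\mathbb{A}$. These arcs divide the $6k$ strands into pairs. Each arc cuts a disk from $\mathbb{A}$ containing an even number of endpoints of the other arcs. So each pair consists of an odd strand and an even strand.

For $1\leq j\leq2k$, let $N_j$ be the region of $X$ between $T_{j-1}$ and $T_j$. It is a union of slices. Let $e_j$ be the number of strands $d_i$ which are paired with a knotted strand of stage $j$ by $T_{j-1}$, and also with a knotted strand of stage $j$ by $T_j$.

\begin{claim} \label{stagecost}
$\hat g(N_j)-G\geq3k-e_j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{stagecost}]
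The amalgamated splitting of $N_j$ has genus at most $g(X)<2G$, so $T_{j-1}$ and $T_j$ lie on opposite sides of it. At most one side contains $\partial X$. Hence, for $T$ equal to one of $T_{j-1}$ and $T_j$, the manifold $N_j$ is obtained from $T\times I$ by adding $\hat g(N_j)-G$ 1-handles and some 2-handles. Therefore
\begin{equation} \label{handles}
\hat g(N_j)-G\geq\dim H^1(N_j,T;\FF_\epsilon)
\end{equation}
for every character $\epsilon$ of $\pi_1(N_j)$. The character need not extend to $X$.

Write $N_j=Q\cup(\Omega\times S^1)$, where $Q$ is a copy of the exterior of stage $j$ and $\Omega\subset\mathbb{A}$. The two parts meet in the annuli around the $6k$ strands. Let $\omega$ be a component of $\Omega$. The strands adjacent to $\omega\times S^1$ form a union of pairs, both for $T_{j-1}$ and for $T_j$. Let $\ell$ be the number of pairs. Among these $2\ell$ strands, let $a$ be the number which are cut and $b$ the number which are knotted in stage $j$. Give all $2\ell$ strands the sign $+1$ if $a>0$, and the sign $-1$ if $a=0$.

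The product of all the signs is $+1$, so Lemma~\ref{colorings}(2) gives a local system on $Q$ with these signs on the meridians. Extend it over each $\omega\times S^1$ by pulling back from $S^1$. The annulus around each strand deformation retracts to its boundary circle in $T$. So Mayer--Vietoris gives
$$H^1(N_j,T)\cong H^1(Q,Q\cap T)\oplus\bigoplus_\omega H^1\bigl(\omega\times S^1,(\omega\times S^1)\cap T\bigr).$$
If $a>0$, the coefficients on $\omega\times S^1$ are constant. Since $\omega$ is connected and meets $T$ in $\ell$ disjoint arcs, its summand has dimension at least $\ell-1$. Combining this with Lemma~\ref{colorings}(2), the dimension of $H^1(N_j,T)$ is at least the sum over $\omega$ of
$$a+\ell-1\quad\text{if }a>0,\qquad\qquad b\quad\text{if }a=0.$$

Knotted strands are odd, so $b\leq\ell$. The contribution of $\omega$ is therefore at least $a+b$, unless $a>0$ and $b=\ell$, when it is $a+b-1$. In that case every odd strand adjacent to $\omega$ is knotted. The cut strands adjacent to $\omega$ are then among the $d_i$, and each is paired with a knotted strand by both $T_{j-1}$ and $T_j$. So there are at most $e_j$ exceptional components. The sum of $a+b$ over all $\omega$ is $3k$, and the claim follows from \eqref{handles}.
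\end{proof}

If $j$ is odd, the knotted strands of stage $j$ are the $u_i$, and those of stage $j+1$ are the $v_i$. The surface $T_j$ pairs each $d_i$ with only one strand, so $e_j+e_{j+1}\leq k$. Summing Claim~\ref{stagecost} over $j=1,\dots,2k$ gives
$$\sum_j\bigl(\hat g(N_j)-G\bigr)\geq6k^2-k^2=5k^2.$$
Let $N_-$ and $N_+$ be the regions of $X$ beyond $T_0$ and $T_{2k}$. Each has $\hat g\geq G$. Thus
$$g(X)=\hat g(N_-)+\sum_j\bigl(\hat g(N_j)-G\bigr)+\bigl(\hat g(N_+)-G\bigr)\geq G+5k^2=2G-1,$$
contrary to our assumption.
\end{proof}

\begin{lem} \label{spine}
\hfill
\begin{enumerate}
\item Every front is $\pi_1$-injective in $X$.
\item Let $S$ be a closed surface in $\Int X$ of total genus at most $8G^2$. Then each block has a spine, transverse to $S$, which meets $S$ only in circles bounding disks in the faces of the spine.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a block $B$. We run one argument in two settings. In the first, the ambient manifold is $B$, and $S$ is a properly embedded disk with boundary in the top or bottom of $B$. In the second, the ambient manifold is $X$, the surface $S$ is as in (2), and the fronts are already known to be $\pi_1$-injective in the blocks containing them. In both settings, $\pi_1(B^\pm)$ injects into the fundamental group of the corresponding side of $\Theta$. Write $g$ for the total genus of $S$.

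Choose a product neighborhood $\Theta\times[0,1]$, and compressing disks beyond it with boundaries in $\Theta\times\{0\}$ and $\Theta\times\{1\}$. Shrink the disks by an isotopy supported near them, carrying the product structure along, until they miss $S$. Make the projection to $[0,1]$ a Morse function on $S$ with distinct critical values. Choose regular values $0=s_0<\dots<s_r=1$, with at most one critical value between consecutive ones. Let $c_i$ be the set of isotopy classes of essential nonperipheral curves of $\Theta$ which occur in $S\cap(\Theta\times\{s_i\})$. The classes in $c_i\cup c_{i+1}$ can be realized disjointly.

We claim some $c_i$ is empty. If not, then $c_0$ is within distance one of $\DD^-$, and $c_r$ is within distance one of $\DD^+$. Choose indices $a<b$, with $b-a$ minimal, such that $c_a$ is within distance one of $\DD^-$ and $c_b$ is within distance one of $\DD^+$. Call the levels $s_i$ with $a<i<b$ \emph{inner}. No inner $c_i$ meets $\DD^-\cup\DD^+$.

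At an inner level, a curve which is trivial in $S$ is trivial in $\Theta$. For otherwise, among the curves at that level which are trivial in $S$ but not in $\Theta$, take one innermost in $S$. It is null-homotopic on one side of $\Theta$, hence in $B^-$ or $B^+$. It is not peripheral, because meridians are nontrivial in homology. By Dehn's Lemma it belongs to $\DD^-\cup\DD^+$, which is impossible.

Now let $\alpha$ be a curve at an inner level, whose class lies in some inner $c_i$ but not in $c_{a+1}\cup c_{b-1}$. Suppose an annulus in $S$ joins $\alpha$ to another curve at an inner level. Let $\alpha'$ be the first core of this annulus after $\alpha$ which lies at an inner level. Between $\alpha$ and $\alpha'$, the annulus meets the inner levels only in curves trivial in $S$, and hence trivial in $\Theta$. Deleting the disks they bound in $S$ leaves a planar surface in $\Theta\times[0,1]$, lying between consecutive inner levels. So $\alpha'$ is isotopic to $\alpha$ in $\Theta$. Repeating the argument shows that the far end of the annulus is also isotopic to $\alpha$ in $\Theta$.

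Thus distinct classes of this kind are represented by disjoint, essential, nonparallel curves in $S$, and there are at most $3g$ of them. If there are inner levels, it follows that $c_{a+1}$ and $c_{b-1}$ are joined by a path of length at most $3g+1$. In any case, $B$ has distance at most $3g+5\leq24G^2+5$. This is a contradiction.

So some level of $\Theta$ meets $S$ only in trivial and peripheral curves. Delete from this level a collar of its boundary containing the peripheral curves. Choose the attaching curves of a spine to miss the disks bounded by the remaining curves, and make the attached disks transverse to $S$. This gives a spine as in (2).

In the first setting, exchanging disks now shows that $\partial S$ is null-homotopic in the complement of the spine, which is a collar of $\partial B$. The top and bottom of $B$ are $\pi_1$-injective in $\partial B$, so $\partial S$ is trivial in the one which contains it. Hence they are incompressible in $B$. Each front is a $\pi_1$-injective subsurface of the top of one block and of the bottom of the next. So $\pi_1(X)$ is an iterated amalgamated product along the fronts, which proves (1). The second setting now applies, and proves (2).
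\end{proof}

\begin{lem} \label{standard}
A closed incompressible surface $S\subset X$, with no sphere components and total genus at most $8G^2$, is isotopic to a standard surface.
\end{lem}

\begin{proof}
Choose spines for all the blocks by Lemma~\ref{spine}(2). Since $S$ is incompressible and $X$ is irreducible, innermost disk isotopies remove all circles of intersection. The complement of a spine in its block is a collar, so we may then push $S$ off every $R_\nu$.

Now $S$ lies in the union of $\CC$ and the product neighborhoods of the fronts. Minimize its intersection with the annuli along which these neighborhoods meet $\CC$. The pieces of $S$ are then incompressible surfaces in products, with meridional boundary. By \cite[\S3]{Wa}, those in the neighborhoods of the fronts are level surfaces, and those in $\CC$ are boundary parallel annuli and tori. The latter can be isotoped to be products with $S^1$.
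\end{proof}

\begin{lem} \label{colorings}
\hfill
\begin{enumerate}
\item If $B$ is an ordinary block and $\epsilon$ sends its meridians to $-1$, then $H_2(B;\FF_\epsilon)\neq0$.
\item Let $Q$ be the exterior of a stage, and assign signs to its strands with product $+1$. There is a character $\epsilon$ taking these values on the meridians such that, if $F$ is the top or the bottom of $Q$, then $\dim H^1(Q,F;\FF_\epsilon)$ is at least the number of cut strands of sign $+1$ plus the number of knotted strands of sign $-1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Subsection~\ref{local}, we may count lifts to $S_3$ using model blocks. A model block is obtained from $F\times I$, where $F$ is its bottom, by gluing on a trefoil exterior along a meridional annulus. A homomorphism to $S_3$ extends over the trefoil group in three ways if it sends the meridian to a transposition, and in at least one way otherwise.

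In (1), therefore, $B$ has three times as many lifts as $F$. The groups $H^0$ vanish, so $\dim H^1(B)=\dim H^1(F)+1$. Since $\chi(B)=\chi(F)$, we get $\dim H^2(B)=1$. The local system is self-dual, so $H_2(B)\neq0$.

For (2), let $F$ be the bottom of $Q$, and first omit the trefoils. What remains is homotopy equivalent to $F$ with $2k$ annuli attached. Each annulus joins one of the curves of step (2) to the boundary curve of the corresponding cut strand. The curves of step (2) together do not separate $F$. So there is a character of $\pi_1(F)$ with the assigned values on $\partial F$, whose value on each of these curves is the sign of its strand. It extends over the annuli, and then over the trefoil exteriors.

Now count the lifts which equal $\epsilon$ on $\pi_1(F)$. Each annulus contributes a generator, and one relation saying that this generator conjugates one meridian to the other. If the strand has sign $+1$, both meridians map to the identity, and there are three choices for the image of the generator. Otherwise there is at least one. Each trefoil on a strand of sign $-1$ triples the count again. This proves the bound for the bottom of $Q$. The same count applies to the top, since $Q$ has the same description upside down.
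\end{proof}

\begin{cor} \label{hyperbolic}
The knot $C_k$ is hyperbolic.
\end{cor}

\begin{proof}
By Lemma~\ref{standard}, an incompressible torus in $X$ is isotopic into $\CC$, so it is boundary parallel. By Theorem~\ref{lower}, $t(C_k)>1$, so $C_k$ is neither trivial nor a torus knot. Thurston's theorem \cite{Th} applies.
\end{proof}

\section{Deriving a Heegaard splitting of the exterior of the satellite}

Let $Y$ be the exterior in $V$ of a pattern $P$ which misses a pair of pants $\Pi$. Let $\Pi\times[0,1]$ be a product neighborhood of $\Pi$ in $Y$, and let $Y'$ be the closure of its complement. Then $Y'$ is connected, and its boundary consists of a surface of genus two and the torus around $P$. Let $c$ be a bound for the cost of attaching $Y'$ along the surface of genus two. This constant depends only on $P$.

\begin{prop} \label{upper}
The Heegaard genus of $E(P(C_k))=X\cup Y$ is at most $9k^2+10k+7+c$.
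\end{prop}

\begin{proof}
We first line up the strands of $C_k$ with $k$ parallel copies of $\Pi$. Label the components $\partial_1,\partial_2,\partial_3$ of $\partial\Pi$ in their cyclic order along $V$. With a suitable labelling, and after reversing $[0,1]$ if necessary, the parameter in $[0,1]$ increases along the direction of $C_k$ on $\partial_1\times[0,1]$ and $\partial_3\times[0,1]$, and decreases along it on $\partial_2\times[0,1]$.

Choose disjoint intervals $J_1<\dots<J_k$ in $[0,1]$, with $0\in J_1$ and $1\in J_k$. Along $V$, the annuli over these intervals occur in the cyclic order
$$\partial_1\times J_1,\dots,\partial_1\times J_k,\quad\partial_2\times J_k,\dots,\partial_2\times J_1,\quad\partial_3\times J_1,\dots,\partial_3\times J_k.$$
Along $C_k$, the named strands occur in the order
$$u_1,\dots,u_k,\quad d_k,\dots,d_1,\quad v_1,\dots,v_k,$$
and the knot runs up the $u_i$ and $v_i$, and down the $d_i$. So after an isotopy of the gluing, $\partial\Pi\times J_i$ is identified with the annuli around $u_i,d_i,v_i$, with the parameter increasing from bottom to top. Arrange that a short initial interval of $J_i$ corresponds to the top of the first end block, and that the rest of $J_i$ is divided into $2k+2$ intervals corresponding to the stages.

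Now build $X\cup Y$ from a ball.
\begin{enumerate}
\item The first end block is a handlebody of genus $q+3k+1=G+1$ with a 2-handle attached. It costs $G+1$.
\item For each $i$, attach the part of $\Pi\times J_i$ over the initial interval along its three vertical annuli. Each such attachment costs two.
\item Attach the stages in order, each with its share of the products $\Pi\times J_i$. In every stage $\{d_i,x_i,y_i\}=\{d_i,u_i,v_i\}$, so Theorem~\ref{fold} applies. Each of the $2k+2$ stages costs at most $2k+2$.
\item Attach the second end block along its bottom. Its lower half costs one, and its upper half consists of 2-handles.
\item Attach the $k-1$ copies of $\Pi\times I$ which lie between the products $\Pi\times J_i$. These are handlebodies attached along their entire boundaries, so they cost nothing. Finally attach $Y'$, at cost at most $c$.
\end{enumerate}
The total cost is at most
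$$(5k^2+2)+2k+(2k+2)^2+1+c=9k^2+10k+7+c.$$
This is the required bound.
\end{proof}

\begin{rem}
A pattern which misses a pair of pants has winding number zero. Our argument does not decide whether $t(P(C))\geq t(C)$ for all patterns of nonzero winding number.
\end{rem}

\end{document}
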